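\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SM}{\Sigma_{\mathrm M}}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Tr}{Tr}

\title[Positive curvature on a quarter of $bP_{12m}$]{Positive sectional curvature on a subgroup of index four in $bP_{12m}$}
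\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 57R55, 57R60, 11F20}
\keywords{Homotopy sphere, positive sectional curvature, $G$-signature theorem, cotangent sum}

\begin{document}
\begin{abstract}
We prove that in every dimension $n\equiv11\pmod{12}$, every homotopy sphere bounding a parallelizable manifold of signature divisible by $32$ has a metric of strictly positive sectional curvature. These spheres make up one quarter of the group $bP_{n+1}$. For two thirds of all dimensions $4k-1$ we obtain a subgroup of index at most $56$ in $bP_{4k}$ consisting of positively curved spheres. The attaching maps are supported near a binary dihedral orbit of a linear $S^3$-action. Their smooth types are given by cotangent sums, which we evaluate for suitably chosen representations.
\end{abstract}
\maketitle

\section{Introduction}

How much a smooth structure on a sphere is restricted by positive sectional curvature is now known in dimension seven. He, Liu and Yau~\cite{HLY} proved that all $28$ oriented homotopy seven-spheres carry such a metric.

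Let $\Theta_n$ be the group of oriented homotopy $n$-spheres, and let $bP_{n+1}$ be the subgroup of those that bound parallelizable manifolds. Thus $\Theta_7=bP_8$. For $k\ge2$, Kervaire and Milnor~\cite{KM} showed that $bP_{4k}$ is cyclic. It is generated by the Milnor sphere $\SM$, and a homotopy sphere bounding a parallelizable manifold of signature $8s$ represents $s\SM$. The order of the group is
\begin{equation}\label{eq:order}
 |bP_{4k}|=2^{2k-2}\,(2^{2k-1}-1)\cdot\operatorname{numerator}\bigl(4|B_{2k}|/k\bigr),
\end{equation}
where $B_2=1/6$, $B_4=-1/30,\dots$ are the Bernoulli numbers. It grows faster than exponentially. The seven-dimensional theorem is the first case of the following question.
\begin{quote}
\emph{What proportion of the spheres in $bP_{4k}$ admit positive sectional curvature?}
\end{quote}
For positive Ricci curvature the answer is all of them, by Wraith~\cite{Wraith}.

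The two-disk method of~\cite{HLY} was extended by Deng, Hu and Zhang~\cite{DHZ} and by Galaz-Garc\'ia~\cite{GG1} to a general class of attaching maps, recalled in Section~\ref{sec:models}. This led to complete answers in dimensions $8$, $9$, $10$ and $13$ \cite{GG1,CDNZ,HLY9,CDN}, and to examples in infinitely many even dimensions~\cite{GG3}. In dimensions $4k-1$, the even multiples of $\SM$ in dimension $11$ were obtained in~\cite{DHZ}, and a family of fifteen-spheres in~\cite{CDZ}. Galaz-Garc\'ia~\cite{GG2} found positively curved exotic spheres for all $k\ge3$ not divisible by $64$. Liu, Liu and Yau~\cite{LLY} strengthened the curvature condition, and record at least $496$, $1017$, $32704$, $65506$ and $1048448$ classes in dimensions $11$, $15$, $19$, $23$ and $27$. These counts rest mainly on the Eells--Kuiper invariant. That invariant takes fewer than $16^k$ values on $bP_{4k}$, so for large $k$ it can distinguish only a vanishing fraction of the group.

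\subsection{Main results}
We show that a fixed proportion of the group is positively curved in infinitely many dimensions.

\begin{theorem}\label{thm:main}
Let $k\ge6$ be divisible by $3$, or let $k\ge16$ be divisible by $8$. Then every homotopy $(4k-1)$-sphere that bounds a parallelizable manifold of signature divisible by $32$ admits a smooth metric of strictly positive sectional curvature. These spheres form the subgroup $4\,bP_{4k}$, of index four in $bP_{4k}$.
\end{theorem}

\begin{remark}
Together with~\cite{DHZ} for $k=3$, this covers every dimension $n\equiv11\pmod{12}$. In dimension $23$ it gives $362\,106\,112$ oriented diffeomorphism classes.
\end{remark}

Further dimensions are reached at the cost of a larger index.

\begin{theorem}\label{thm:further}
Every element of $s\cdot bP_{4k}$ admits a metric of strictly positive sectional curvature in the following cases.
\begin{enumerate}
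\item[(a)] $s=p-\eps$, where $\eps=\pm1$ and $p\equiv\eps\pmod8$ is a prime such that $p-1$ is a proper divisor of $2k$.
\item[(b)] $s=56\cdot7^{\nu}$, where $k\ge5$, $k\equiv2\pmod3$, and $7^\nu$ is the largest power of $7$ dividing $2k-1$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} and the case $\nu=0$ of (b) give index at most $56$ for a set of $k$ of density $2/3$.

Both theorems come from one formula. To each orthogonal representation $V$ of $S^3$ is attached a subgroup $\cS(V)\subset\Theta_{\dim V}$ of positively curved spheres; see Section~\ref{sec:models}. Let $H_l$ be the real irreducible representation of dimension $2l+1$, and let $U_t=\operatorname{Sym}^{2t-1}\Cc^2$, of real dimension $4t$. We use
\begin{equation}\label{eq:V}
 V=H_l\oplus U_t^{\oplus m},\qquad l\text{ odd},\quad m\ge0,\qquad
 \dim V=4k-1,\quad k=\frac{l+1}2+tm.
\end{equation}
Call a prime $p\ge7$ \emph{admissible} for $V$ if
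\[
 p\le l<2p\qquad\text{and}\qquad 2t-1<p.
\]
For such a prime put $c(z)=(z+1)/(z-1)$ and
\begin{gather}
 \Gamma(z)=\prod_{i=1}^{l-p}c(z^{2i}),\qquad
 A(z)=c(z)^2\prod_{i=1}^{t}c(z^{2i-1})^{2m},\notag\\
 \Delta_p(V)=\frac14\sum_{\zeta^p=1,\ \zeta\ne1}
 \Gamma(\zeta)\,\frac{A(\zeta)-A(\zeta)^{-1}}{\zeta+\zeta^{-1}}.\label{eq:Delta}
\end{gather}

\begin{theorem}[Smooth type of a dihedral twist]\label{thm:formula}
If $p$ is admissible for $V$, then there is $e\ge0$ such that $p^e\Delta_p(V)$ is an integer and
\[
 p^e\Delta_p(V)\,\SM\in\cS(V).
\]
\end{theorem}

\begin{remark}
We do not prove that all of $bP_{4k}$ is positively curved for any $k\ge3$, and we do not obtain a bounded index for every $k$. The number $\Delta_p(V)$ is always divisible by four (Lemma~\ref{lem:two}), so the twists used here cannot lower the index in Theorem~\ref{thm:main}.
\end{remark}

\subsection{The construction}
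The curvature input is quoted, and the new work is topological and arithmetic. An admissible prime $p$ gives an orbit in the unit sphere of $V$ with binary dihedral isotropy of order $4p$. Section~\ref{sec:twist} constructs an attaching map supported in a tube around this orbit. Its lift to a $p$-fold cover of the tube is isotopic to the identity. Section~\ref{sec:filling} deduces that a $p$-power multiple of the twisted sphere bounds a parallelizable manifold, and Section~\ref{sec:signature} computes the signature. Measuring a diffeomorphism by the equivariant signature of a filling is a classical idea; see Atiyah--Singer~\cite[\S7]{AS} and Browder--Petrie~\cite{BP}. The resulting sums are relatives of those of Hirzebruch and Zagier~\cite{HZ,Zagier}.

The construction is closed under connected sum only for a fixed $V$. We therefore need one representation that works at all prime factors of \eqref{eq:order} at once. In general \eqref{eq:Delta} is the difference of two terms that are exponential in $k$, and we have no control of its prime factors. Section~\ref{sec:sums} gives infinite families of representations for which one term vanishes and the other is a power of $p$ times a constant independent of $k$.

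\subsection{Conventions and notation}
We write $G=S^3\subset\Hh$ and $T=G\cap\Cc$. The symbol $\Cc_w$ denotes the real representation of $T$ on $\Cc$ in which $z$ acts by $z^w$. As real representations of $T$,
\begin{equation}\label{eq:weights}
 H_l=\Rr\oplus\Cc_2\oplus\Cc_4\oplus\dots\oplus\Cc_{2l},\qquad
 U_t=(\Cc_1\oplus\Cc_3\oplus\dots\oplus\Cc_{2t-1})^{\oplus2}.
\end{equation}
The unit disk and sphere of $V$ are $D(V)$ and $S(V)$, and $n=\dim V$. A map into $G$ is called equivariant with respect to the conjugation action on $G$. A framing is a stable trivialization of the tangent bundle, and $\SO$ is the stable special orthogonal group.

\section{The quaternionic models}\label{sec:models}

We recall the spheres to which the two-disk method applies, and then locate the orbit at which we twist.

\subsection{Star spheres}
Let $V$ be an oriented orthogonal representation of $G$ of dimension $n\ge7$. Let $\beta:S(V)\to G$ be smooth, with $\beta(gx)=g\beta(x)g^{-1}$. Then
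\[
 \sigma_\beta(x)=\beta(x)^{-1}x
\]
is an orientation-preserving diffeomorphism of $S(V)$, and $\sigma_\beta\sigma_\gamma=\sigma_{\beta\gamma}$. The twisted sphere $\Sigma_\beta=D(V)\cup_{\sigma_\beta}(-D(V))$ is called a \emph{star sphere}. The construction is due to Dur\'an--Rigas~\cite{DR} and Speran\c ca~\cite{Sp}. Composition of attaching maps corresponds to connected sum, so the star spheres of $V$ form a subgroup $\cS(V)\subset\Theta_n$; see \cite[Lemma~2.1]{GG2}.

\begin{theorem}[{\cite[Proposition~5.1]{DHZ}, \cite[Remark~4.4]{GG1}}]\label{thm:curv}
For every $V$, every sphere in $\cS(V)$ admits a smooth metric of strictly positive sectional curvature.
\end{theorem}

This extends the construction of~\cite{HLY} and uses the gluing theorem of Reiser and Wraith~\cite{RW}. It is stated in this form in \cite[Theorem~2.2]{GG2}. By \cite[Theorem~A]{LLY}, the metrics can be chosen with strongly positive curvature, so the same is true in Theorems~\ref{thm:main} and~\ref{thm:further}.

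\subsection{A binary dihedral orbit}
Until the end of Section~\ref{sec:signature}, $V$ is as in \eqref{eq:V} and $p$ is admissible. In particular $k\ge4$. Put
\[
 C=\langle e^{\pi\qi/p}\rangle,\qquad J=\langle\qj\rangle,\qquad K=CJ.
\]
These groups have orders $2p$, $4$ and $4p$. The group $K$ is the union of $C$ and the $p$ conjugates of $J$. Any two of these $p+1$ subgroups meet in $\{\pm1\}$.

\begin{lemma}[The slice]\label{lem:slice}
Some $x_0\in S(V)$ has isotropy group $K$. The slice representation at $x_0$ is $N=L\oplus N'$, where $L$ is a line on which $C$ acts trivially and $\qj$ acts by $-1$, and
\begin{equation}\label{eq:N}
 N'\cong\bigoplus_{2\le i\le l,\ i\ne p}\Cc_{2i}\ \oplus\ U_t^{\oplus m}
\end{equation}
as a representation of $C$. Every $h\in C\setminus\{\pm1\}$ has fixed space $L$ in $N$.
\end{lemma}

\begin{proof}
The element $\qj$ inverts $T$. It therefore preserves the plane $\Cc_{2p}\subset H_l$ and acts on it as a reflection. Let $x_0$ be a unit vector on the axis of this reflection. Its stabilizer in the normalizer of $T$ is $K$. A proper closed subgroup of $\SO(3)$ containing a rotation of order $p\ge7$ preserves the axis of that rotation. Hence the full stabilizer normalizes $T$ and equals $K$.

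We have $V\cong\Rr x_0\oplus\operatorname{Im}\Hh\oplus N$ as representations of $K$. Under $C$, the plane $\Cc_{2p}$ is trivial and $\operatorname{Im}\Hh=\Rr\oplus\Cc_2$. So \eqref{eq:weights} gives $N=L\oplus N'$, with $N'$ as in \eqref{eq:N}. By admissibility, no weight of $N'$ is divisible by $p$, which proves the last assertion.

The vectors $x_0$ and $\frac{d}{d\tau}e^{\tau\qi}x_0|_{\tau=0}$ span $\Cc_{2p}$, and both are orthogonal to $N$. Thus $L$ is the $T$-fixed line of $H_l$. It is spanned by the zonal harmonic of degree $l$, on which $\qj$ acts by $(-1)^l=-1$.
\end{proof}

We identify a closed invariant tubular neighborhood of $Gx_0$ in $S(V)$ with
\[
 E=G\times_KD(N),\qquad [gh,v]=[g,hv]\quad(h\in K).
\]
Let $b:D(N)\to G$ be smooth, $K$-equivariant and equal to $1$ near the boundary. Define $\beta[g,v]=g\,b(v)^{-1}g^{-1}$ on $E$, and $\beta=1$ elsewhere. This is a smooth $G$-equivariant map. The diffeomorphism $\sigma=\sigma_\beta$ is supported in the interior of $E$, where
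\begin{equation}\label{eq:sigma}
 \sigma[g,v]=[g\,b(v),v].
\end{equation}

\section{The twisting map}\label{sec:twist}

The centralizer of $C$ is $T$, so the restriction of $b$ to the interval $D(L)$ is a loop in $T$. We call its degree the \emph{winding number} of $b$.

\begin{proposition}[Twisting map]\label{prop:twist}
There is a smooth $K$-equivariant map $b:D(N)\to G$, equal to $1$ near the boundary, with the following properties.
\begin{enumerate}
\item[(i)] Its winding number is a power of $p$.
\item[(ii)] There is a smooth homotopy $b_\tau$ of $J$-equivariant maps, equal to $1$ near the boundary, with $b_0=1$ and $b_1=b$.
\end{enumerate}
\end{proposition}

We build $b$ cell by cell. Each obstruction is removed by composing with one fixed self-map of $G$.

\begin{lemma}\label{lem:f}
There is a continuous $K$-equivariant map $f:G\to G$ with $f(z)=z^p$ for $z\in T$, which is $J$-equivariantly homotopic to the constant map $1$ relative to the point $1$.
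\end{lemma}

\begin{proof}
Identify $S(\operatorname{Im}\Hh)$ with the Riemann sphere so that $\pm\qi$ become $0,\infty$ and $\pm\qj$ become $\pm1$. Then $K$ acts through the dihedral group generated by $w\mapsto e^{2\pi\qi/p}w$ and $w\mapsto1/w$. The map $u(w)=w^{p+1}$ commutes with this group. It fixes $\pm\qi$ and sends both $\pm\qj$ to $\qj$. Put
\[
 f_1(\cos\tau+w\sin\tau)=\cos p\tau+u(w)\sin p\tau,\qquad 0\le\tau\le\pi,\quad w\in S(\operatorname{Im}\Hh).
\]
This is the suspension of $u$ followed by the $p$-th power map. It is $K$-equivariant, has degree $p(p+1)$, and restricts to $z\mapsto z^p$ on $T$.

The group $K/\{\pm1\}$ has order $2p$ and acts on $G$ effectively, preserving orientation. Choose a small ball with $2p$ disjoint translates. Change $f_1$ inside this ball by adding a map of degree $-(p+1)/2$, and change it equivariantly inside the translates. The resulting map $f$ has degree zero. It agrees with $f_1$ on $T$ and on the circle $T'=\{e^{\tau\qj}\}$ fixed by $J$.

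Since $f(e^{\pm\tau\qj})=e^{p\tau\qj}$ for $0\le\tau\le\pi$, the map $f|_{T'}$ is null-homotopic in $T'$ relative to $1$. As a $J$-space, $G$ is obtained from $T'$ by attaching two $2$-cells and then two $3$-cells, each pair being interchanged by $\qj$. As $\pi_2(G)=0$, we can deform $f$ equivariantly to a map that is constant on the $2$-skeleton. Its degrees on the two $3$-cells are equal, because $\qj$ preserves orientation, and their sum is zero. Both vanish, and the null-homotopy can be completed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
Put $b=1$ on $S(N)$ and $b(v)=-e^{\pi\qi v}$ for $v\in[-1,1]=D(L)$. By Lemma~\ref{lem:slice} this map is $K$-equivariant. Its winding number is one.

The disk $D(N)$ is obtained from $S(N)\cup D(L)$ by attaching finitely many equivariant cells $K/H\times D^r$. Each $H$ has order prime to $p$ by Lemma~\ref{lem:slice}, so after conjugation $H\subset J$. Suppose that $b$ is defined on the boundary of such a cell. It extends over the cell if the induced map $S^{r-1}\to G^H$ is null-homotopic; for $r=0$ there is no condition. The homotopy of Lemma~\ref{lem:f} restricts to a null-homotopy of $f:G^H\to G^H$. Hence $f\circ b$ extends. We replace $b$ by this extension, which multiplies the winding number by $p$ and keeps the boundary value $1$.

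After the last cell, compose with $f$ once more. The resulting map is $J$-equivariantly null-homotopic relative to $S(N)$. A radial reparametrization makes the map and the homotopy equal to $1$ near $S(N)$. Equivariant smooth approximation \cite[Theorem~VI.4.2]{Bredon} completes the proof.
\end{proof}

The pointwise power $b^p$ again has properties (i) and (ii), with homotopy $b_\tau^p$. It replaces $\sigma$ by $\sigma^p$.

\section{The framed filling}\label{sec:filling}

Let $\phi$ be a diffeomorphism of a compact manifold $P$ that is the identity near $\partial P$. The \emph{open book} $M(P,\phi)$ is obtained from $\partial(P\times D^2)$ by cutting along the page $P\times\{1\}$ and regluing by $\phi$. If $P$ is a disk in $S^{n-1}$, this is, up to orientation, the twisted sphere of $\phi$ extended by the identity.

Formula \eqref{eq:sigma} defines lifts $\widehat\sigma$ and $\widetilde\sigma$ of $\sigma$ to the covers
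\[
 \widehat E=G\times D(N),\qquad\widetilde E=G\times_JD(N).
\]
Put $M=M(E,\sigma)$, $\widetilde M=M(\widetilde E,\widetilde\sigma)$ and $\widehat M=M(\widehat E,\widehat\sigma)$. The group $K$ acts freely on $\widehat M$ by $h(g,v)=(gh^{-1},hv)$, with $\widehat M/K=M$ and $\widehat M/J=\widetilde M$. The homotopy $b_\tau$ gives a $J$-equivariant isotopy from the identity to $\widehat\sigma$. It descends to an isotopy $\widetilde\sigma_\tau$ of $\widetilde E$. This yields an identification
\begin{equation}\label{eq:trivial}
 \widetilde M\cong\partial(\widetilde E\times D^2)
\end{equation}
compatible with the principal $J$-covers of the two sides.

\begin{proposition}[Framed filling]\label{prop:filling}
The map $b$ in Proposition~\ref{prop:twist} can be chosen so that the following holds. There are a power $q$ of $p$ and a compact framed $4k$-manifold $W$, with a principal $K$-cover $\widehat W$, such that $\partial\widehat W$ consists of $q$ copies of $\widehat M$ and
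\begin{gather}
 \sign(\widehat W/J)=\sign(\widehat W/\{\pm1\})=0,\label{eq:zero}\\
 q\,\Sigma_\beta=\pm\tfrac18\sign(W)\,\SM\quad\text{in }\Theta_n.\label{eq:class}
\end{gather}
\end{proposition}

We first frame $M$. We then fill a multiple of $M$ and move the filling into the sphere.

\subsection{The framing}
Choose a closed disk $D^{n-1}\subset S(V)$ containing $E$ in its interior. A trivialization of its tangent bundle gives trivializations for $E$ and $\widetilde E$, and product framings of $E\times D^2$ and $\widetilde E\times D^2$.

\begin{lemma}\label{lem:framing}
After replacing $b$ by $b^p$, the manifold $M$ has a framing that agrees with the product framing on $\partial E\times D^2$, and whose lift to $\widetilde M$ extends over $\widetilde E\times D^2$ under \eqref{eq:trivial}.
\end{lemma}

\begin{proof}
Let $Z$ be the mapping cone of $\widetilde E/\partial\widetilde E\to E/\partial E$. The covering $G/J\to G/K$ induces an isomorphism on $H_0$, on $H_1=\Zz/4$ and on $H_2=0$. It induces multiplication by $p$ on $H_3$. By the Thom isomorphism, the only nonzero reduced homology group of $Z$ is $H_{n-1}(Z)=\Zz/p$. It is generated by the fundamental class of $E$. Since $\pi_{n-1}\SO=0$ and $\pi_n\SO=\Zz$, there is a natural isomorphism
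\[
 [Z,\SO]\cong H^n(Z;\Zz)\cong\Zz/p.
\]
The self-map of $Z$ defined by $\sigma$ and $\widetilde\sigma$ acts trivially on this group, because $\sigma$ preserves orientation.

Regard the derivative $d\sigma$ as a based map $E/\partial E\to\SO$, using the retraction of the positive general linear group onto $\SO$. The derivatives $d\widetilde\sigma_\tau$ are a null-homotopy of its lift. Together they define a class $o(\sigma)\in[Z,\SO]$. The path $\tau\mapsto d\widetilde\sigma_\tau\circ\widetilde\sigma_\tau^{\,i}$ is homotopic to $\tau\mapsto d\widetilde\sigma_\tau\circ\widetilde\sigma^{\,i}$ with fixed endpoints. So the chain rule gives
\[
 o(\sigma^p)=\sum_{i=0}^{p-1}(\sigma^i)^*o(\sigma)=p\,o(\sigma)=0.
\]

After the replacement, then, $d\sigma$ has a null-homotopy relative to $\partial E$ whose lift is homotopic to $d\widetilde\sigma_\tau$ with fixed endpoints. Use this null-homotopy to adjust the product framing in a collar of the page along which we reglue. This frames $M$. Under \eqref{eq:trivial}, the lifted framing is homotopic to the product framing.
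\end{proof}

\subsection{The filling}
\begin{proof}[Proof of Proposition~\ref{prop:filling}]
The framed manifold $M$ and its $K$-cover define a bordism class $[M]\in\Omega_n^{\mathrm{fr}}(BK)$. Its transfer to $\Omega_n^{\mathrm{fr}}(BJ)$ is $[\widetilde M]$, which is zero by Lemma~\ref{lem:framing}. The transfer followed by the projection is induced by a stable self-map of $BK_+$ that is multiplication by $p$ on integral homology \cite[Chapter~4]{Adams}. By the Atiyah--Hirzebruch spectral sequence, this composite is an automorphism of $\Omega_n^{\mathrm{fr}}(BK)\otimes\Zz[1/p]$. Hence $q[M]=0$ for some power $q$ of $p$. Let $W$ be a null-bordism over $BK$.

Glue $q$ copies of $\widetilde E\times D^2$ to $\widehat W/J$. The result is a closed framed manifold, so its signature is zero. The added pieces have no homology in degree $2k$, and Novikov additivity gives $\sign(\widehat W/J)=0$. The same argument applies to the double cover $\widehat W/\{\pm1\}$. This proves \eqref{eq:zero}.

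Let $P$ be the closure of $D^{n-1}\setminus E$. Attach a copy of $P\times D^2$ to each boundary component of $W$ along $\partial E\times D^2$, and call the result $W'$. The framings match by Lemma~\ref{lem:framing}. The boundary of $W'$ consists of $q$ copies of $M(D^{n-1},\sigma)=\pm\Sigma_\beta$.

The manifold $\partial E$ is finitely covered by $S^3\times S^{4k-6}$, so $H_{2k-1}(\partial E;\Qq)=0$. By Mayer--Vietoris, $H_{2k}(W';\Qq)$ is spanned by classes from $W$ and from the copies of $P\times D^2$. The latter can be pushed into $P\times S^1\subset\partial W'$, so they lie in the radical of the intersection form. Thus $\sign W'=\sign W$.

Finally, make $W'$ connected by framed connected sums, and join its boundary components by removing neighborhoods of arcs. This gives a parallelizable manifold of the same signature with boundary $\pm q\Sigma_\beta$. Equation~\eqref{eq:class} follows from \cite[Theorem~7.5]{KM}.
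\end{proof}

\section{The signature of the filling}\label{sec:signature}

Let $d$ be the winding number of the map $b$ in Proposition~\ref{prop:filling}.

\begin{proposition}[Signature]\label{prop:sign}
We have $\tfrac18\sign W=\pm\,q\,d\,p^{-2}\Delta_p(V)$.
\end{proposition}

We first discard the elements of $K$ of order prime to $p$. We then close up $\widehat W$ so that the remaining elements fix only two-spheres.

\subsection{Averaging}
For $h\in K$, let $\Sign(h)$ be the equivariant signature of $h$ on $\widehat W$. This is a class function, and
\[
 \sign(\widehat W/H)=\frac1{|H|}\sum_{h\in H}\Sign(h)\qquad(H\subset K).
\]
By \eqref{eq:zero}, the sum of $\Sign(h)$ vanishes over $\{\pm1\}$ and over each conjugate of $J$. Therefore
\begin{equation}\label{eq:average}
 \sign W=\frac1{4p}\sum_{h\in C\setminus\{\pm1\}}\Sign(h).
\end{equation}

\subsection{The fixed spheres}
The manifold $\widehat M$ is a bundle with fibre $G$ over the sphere
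\[
 \partial(D(N)\times D^2)\cong S^{4k-4}.
\]
It is obtained from the trivial bundle by regluing over one page by right multiplication by $b$. Replace the fibre $G$ by the unit ball of $\Hh$. This gives a $K$-manifold $Q$ with $\partial Q=\widehat M$ and $H_{2k}(Q)=0$. Glue $q$ copies of $Q$ to $\widehat W$ to obtain a closed oriented $K$-manifold $X$. By additivity \cite[\S7]{AS}, the equivariant signature of $h$ on $X$ is $\Sign(h)$.

Let $h\in C\setminus\{\pm1\}$. By Lemma~\ref{lem:slice}, its fixed set in $X$ consists of $q$ copies of the two-sphere $F=\partial(D(L)\times D^2)$ in the zero section of $Q$. The normal bundle of $F$ is the sum of the trivial bundle $F\times N'$ and the bundle with fibre $\Hh$. Give $\Hh$ the complex structure of right multiplication by $-\qi$, so that $h$ acts as the scalar $h$. Over $F$, the regluing map is the loop $b|_{D(L)}$ of scalars. Hence the second summand is $\lambda\oplus\lambda$, where $\lambda$ is a complex line bundle of degree $\pm d$.

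We use the following case of the $G$-signature theorem \cite[Theorem~6.12]{AS}; see also~\cite{HZ}. Suppose that the normal bundle of a fixed two-sphere $F$ is a sum of complex line bundles, with Chern classes $x_\alpha$, on which $h$ acts by scalars $z_\alpha\ne\pm1$. Then $F$ contributes
\[
 \Bigl\langle\prod_\alpha c(z_\alpha e^{2x_\alpha}),[F]\Bigr\rangle
\]
to the equivariant signature. Here $F$ is oriented compatibly with $X$ and the complex normal bundle.

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
The derivative of $c(he^{2x})$ at $x=0$ is $1-c(h)^2$. Hence
\[
 \Sign(h)=\pm2qd\;c(h)\bigl(1-c(h)^2\bigr)
 \prod_{2\le i\le l,\ i\ne p}c(h^{2i})\ \prod_{i=1}^tc(h^{2i-1})^{2m}.
\]
The sign does not depend on $h$, since the complex structures do not. For a primitive $p$-th root of unity $\xi$, we have $\prod_{i=1}^{p-1}(\xi^i+1)=1$ and $\prod_{i=1}^{p-1}(\xi^i-1)=p$. So
\begin{equation}\label{eq:full}
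 \prod_{i=1}^{p-1}c(\xi^i)=\frac1p.
\end{equation}
Taking $\xi=h^2$ shows that the first product above equals $\Gamma(h)/(p\,c(h^2))$. Moreover,
\[
 \frac{1-c(h)^2}{c(h)\,c(h^2)}=-\frac4{h+h^{-1}}.
\]
It follows that
\[
 \Sign(h)=\mp\frac{8qd}p\cdot\frac{\Gamma(h)A(h)}{h+h^{-1}}.
\]
The elements of $C\setminus\{\pm1\}$ are the numbers $\pm\zeta$ with $\zeta^p=1$ and $\zeta\ne1$. We have $\Gamma(-\zeta)=\Gamma(\zeta)$. Since $c(-z)=1/c(z)$, we also have $A(-\zeta)=A(\zeta)^{-1}$. Substitution in \eqref{eq:average} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The sphere $p^2q\,\Sigma_\beta$ lies in the group $\cS(V)$. By Propositions~\ref{prop:filling} and~\ref{prop:sign}, it equals $\pm qd\,\Delta_p(V)\SM$, and the coefficient is an integer. Both $q$ and $d$ are powers of $p$.
\end{proof}

\section{The cotangent sums and the main theorem}\label{sec:sums}

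We now choose the representations.

\begin{proposition}[Two families]\label{prop:families}
Let $m\ge0$.
\begin{enumerate}
\item[(a)] Let $p\equiv\eps\pmod8$ be prime, with $\eps=\pm1$, and let $V=H_{2p-3}\oplus U_{(p-1)/2}^{\oplus m}$. Then $2k=(m+2)(p-1)$ and
\[
 \Delta_p(V)=\pm p^{-m-1}(p-\eps).
\]
\item[(b)] Let $V=H_9\oplus U_3^{\oplus m}$. Then $k=5+3m$ and $\Delta_7(V)=\pm8\cdot7^m$.
\end{enumerate}
\end{proposition}

In both cases the prime is admissible and $t=(p-1)/2$. After proving the proposition, we use a second admissible prime of the same representation to lower the power of two.

\subsection{The two families}
Put $\theta=\zeta+\zeta^{-1}$. Then
\begin{equation}\label{eq:theta}
 c(\zeta)^2=\frac{\theta+2}{\theta-2},\qquad
 c(\zeta^2)c(\zeta^4)=\frac{\theta^2-2}{\theta^2-4}.
\end{equation}
The numbers $\pm1,\pm3,\dots,\pm(p-2)$ run through the nonzero residues modulo $p$, and $c(z^{-1})=-c(z)$. So for $t=(p-1)/2$, equation \eqref{eq:full} gives $A(\zeta)=\pm p^{-m}c(\zeta)^2$, with a sign independent of $\zeta$. Consequently
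\begin{equation}\label{eq:twoterms}
 \Delta_p(V)=\pm\tfrac14\bigl(p^{-m}S_+-p^mS_-\bigr),\qquad
 S_\pm=\sum_{\zeta^p=1,\ \zeta\ne1}\frac{\Gamma(\zeta)\,c(\zeta)^{\pm2}}\theta.
\end{equation}
The sums $S_\pm$ do not depend on $m$.

\begin{proof}[Proof of Proposition~\ref{prop:families}]
(a) Here $l-p=p-3$. By \eqref{eq:full} and \eqref{eq:theta},
\[
 \Gamma(\zeta)=\frac1{p\,c(\zeta^{-2})c(\zeta^{-4})}=\frac{\theta^2-4}{p(\theta^2-2)}.
\]
Hence
\[
 pS_\pm=\sum_{\zeta\ne1}R_\pm(\theta),\qquad
 R_\pm(\theta)=\frac{(\theta\pm2)^2}{\theta(\theta^2-2)}.
\]
The functions $R_\pm$ vanish at infinity and have simple poles at $0$ and $\pm\sqrt2$. So they are linear combinations of the functions $R_w(\theta)=1/(\theta-w-w^{-1})$ with $w^8=1$ and $w\ne\pm1$. We have
\[
 R_w(\theta)=\frac1{w-w^{-1}}\Bigl(\frac w{\zeta-w}-\frac{w^{-1}}{\zeta-w^{-1}}\Bigr),\qquad
 \sum_{\zeta^p=1}\frac w{\zeta-w}=\frac{p\,w^p}{1-w^p}.
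\]
Since $w^p=w^\eps$, it follows that
\[
 \sum_{\zeta^p=1}R_w(\theta)=-\frac{p\,c(w^p)}{w-w^{-1}}
 =-\frac{\eps p\,c(w)}{w-w^{-1}}=\eps p\,R_w(2).
\]
Removing the term $\zeta=1$ gives $pS_\pm=(\eps p-1)R_\pm(2)$. Now $R_-(2)=0$ and $R_+(2)=4$, and \eqref{eq:twoterms} proves (a).

(b) Here $\Gamma(\zeta)=c(\zeta^2)c(\zeta^4)$. With $a=\pm2$, the summand of $S_\pm$ is
\[
 \frac{\theta^2-2}{\theta(\theta-a)^2}
 =-\frac1{2\theta}+\frac3{2(\theta-a)}+\frac2{a(\theta-a)^2}.
\]
The number $\theta$ runs twice through the three roots of $\varphi(x)=x^3+x^2-2x-1$. Summing over these roots,
\[
 \sum\frac1{\theta-x}=-\frac{\varphi'(x)}{\varphi(x)},\qquad
 \sum\frac1{(\theta-x)^2}=\frac{\varphi'(x)^2}{\varphi(x)^2}-\frac{\varphi''(x)}{\varphi(x)}.
\]
The first sum equals $-2,-2,6$ at $x=0,2,-2$. The second equals $2,26$ at $x=2,-2$. Therefore
\[
 S_+=2(1-3+2)=0,\qquad S_-=2(1+9-26)=-32,
\]
and \eqref{eq:twoterms} proves (b).
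\end{proof}

\subsection{The power of two}
\begin{lemma}\label{lem:two}
For every $V$ and every admissible $p$, we have $\Delta_p(V)\in4\,\Zz[1/p]$. If $(p,t)=(11,3)$ or $(19,8)$, then $\Delta_p(V)\notin8\,\Zz[1/p]$.
\end{lemma}

\begin{proof}
We know that $\Delta_p(V)\in\Zz[1/p]$ by Theorem~\ref{thm:formula}. Put $\theta_w=\zeta^w+\zeta^{-w}$, and let $\Tr$ be the trace from $\Qq(\theta_1)$ to $\Qq$. We work in the ring of integers of $\Qq(\theta_1)$ with $p$ inverted. For $p\nmid w$, both $\theta_w$ and $\theta_w\pm2$ are units of this ring.

Since $c(z)=1+2/(z-1)$ and $l-p$ is even, $\Gamma(\zeta)$ lies in the ring and is $1$ modulo $2$. Since $c(\zeta^w)^2=1+4/(\theta_w-2)$, we have $A(\zeta)=1+4y$, where
\[
 y\equiv\theta_1^{-1}+m\sum_{i=1}^t\theta_{2i-1}^{-1}\pmod2.
\]
Hence $A(\zeta)-A(\zeta)^{-1}\equiv8y\pmod{16}$. The sum in \eqref{eq:Delta} is twice a trace. It follows that $\Delta_p(V)$ is divisible by four, and that
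\begin{equation}\label{eq:parity}
 \tfrac14\Delta_p(V)\equiv a_1+m\,(a_1+a_3+\dots+a_{2t-1})\pmod2,\qquad
 a_w=\Tr\bigl(\theta_1^{-1}\theta_w^{-1}\bigr).
\end{equation}

Read the indices as nonzero residues modulo $p$, up to sign. We have $\theta_i\theta_j=\theta_{i+j}+\theta_{i-j}$, with $\theta_0=2$, and $\Tr\theta_i=\sum_j\theta_j=-1$. So $\Tr(\theta_i\theta_j)$ is odd exactly when $i=j$. The same relations give $\theta_1^{-1}\equiv\sum_{i\in I}\theta_i\pmod2$, where
\[
 I=\{1,2,5\}\quad(p=11),\qquad I=\{1,2,5,6,9\}\quad(p=19).
\]
Thus $a_w\equiv|I\cap wI|\pmod2$. For $p=11$ and $w=1,3,5$, these cardinalities are $3,1,2$. For $p=19$ and $w=1,3,\dots,15$, they are $5,2,3,2,3,2,2,3$. In both cases the first is odd and the sum is even, so the right side of \eqref{eq:parity} is odd for every $m$.
\end{proof}

\subsection{Proofs of the main results}
By Theorem~\ref{thm:curv}, it suffices in each case to find one representation $V$ such that $\cS(V)$ contains the stated multiple of $\SM$.

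\begin{proof}[Proof of Theorem~\ref{thm:further}]
(a) Write $2k=(m+2)(p-1)$ with $m\ge0$, and take $V$ as in Proposition~\ref{prop:families}(a). By Theorem~\ref{thm:formula}, $\cS(V)$ contains $p^e(p-\eps)\SM$ for some $e\ge0$.

We claim that $p$ does not divide \eqref{eq:order}. Since $p-1$ divides $2k$, the theorem of von Staudt and Clausen shows that $p$ divides the denominator of $B_{2k}$. So $p$ does not divide the numerator of $4|B_{2k}|/k$. Also $2(2^{2k-1}-1)\equiv-1\pmod p$. This proves the claim. Multiplication by $p$ is therefore invertible on $bP_{4k}$, and $(p-\eps)\SM\in\cS(V)$.

(b) Take $V$ as in Proposition~\ref{prop:families}(b). Then $8\cdot7^e\,\SM\in\cS(V)$ for some $e\ge0$. Since $2k\equiv4\pmod6$, Kummer's congruence gives $B_{2k}/2k\equiv B_4/4\not\equiv0\pmod7$. The largest power of $7$ dividing $2^{2k-1}-1=8^{(2k-1)/3}-1$ is $7^{1+\nu}$. So $7^{1+\nu}$ is the largest power of $7$ dividing \eqref{eq:order}, and $8\cdot7^{1+\nu}\,\SM\in\cS(V)$.
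\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k=6+3m$, take $V=H_{11}\oplus U_3^{\oplus m}$. The preceding proof, with $p=7$, gives $8\SM\in\cS(V)$. The prime $11$ is admissible for the same $V$. By Theorem~\ref{thm:formula} and Lemma~\ref{lem:two}, $\cS(V)$ also contains $4r\SM$ for some odd integer $r$. Hence $4\SM\in\cS(V)$.

If $k=16+8m$, take $V=H_{31}\oplus U_8^{\oplus m}$. The prime $17$ gives $16\SM\in\cS(V)$. The prime $19$ is admissible and gives an odd multiple of $4\SM$. Again $4\SM\in\cS(V)$.

In both cases $4\,bP_{4k}\subset\cS(V)$, and Theorem~\ref{thm:curv} provides the metrics. The index is exactly four because \eqref{eq:order} is divisible by four.
\end{proof}

\end{document}
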